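\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\DeclarePairedDelimiter\bars{\lvert}{\rvert}
\DeclarePairedDelimiter\set{\{}{\}}

\title{An extremal characterization of cyclic arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	We prove that, for all $d \geq 2$ and $n \geq 2d+1$, the cyclic arrangement is the only arrangement of $n$ pseudohyperplanes in $\Proj^d$ maximizing the number of cells bounded by all of them.
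	This settles the uniqueness conjecture of Hern\'andez-Ortiz, Knauer, Montejano and Scheucher in the whole range of Roudneff's conjecture.
	We also obtain analogous characterizations in terms of $k$-neighborly reorientations and of faces of lower dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:introduction}

In \cite{Rou91}, Roudneff studied the \textit{complete cells} of an arrangement of $n$ pseudohyperplanes in the real projective space $\Proj^d$, those having a facet on every member of the arrangement.
He showed that for $n \geq 2d+1$ the \textit{cyclic arrangement}, dual to $n$ points on the moment curve, has
\begin{equation}\label{eq:number}
	\sum_{i=0}^{d-2} \binom{n-1}{i}
\end{equation}
of them, and he conjectured that no arrangement has more.

Dually, complete cells count the essentially different ways of moving a configuration of points into convex position by a projective transformation.
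Roudneff's conjecture is therefore a projective relative of the Upper Bound Theorem for polytopes.
In that theorem the cyclic polytope is far from being the only extremal object, since every simplicial neighborly polytope has the same face numbers.

Later work suggested that complete cells behave differently.
Hern\'andez-Ortiz, Knauer, Montejano and Scheucher \cite{HKMS23} found by computer that the cyclic arrangement is the only maximizer for $d = 2$ and $n \leq 10$, for $d = 3$ and $n \leq 7$, and for $d = 4$ and $n \leq 9$.
They conjectured that it is the only maximizer for all $d$ and $n$ \cite[Conjecture~4.4]{HKMS23}.

In this work, we prove their conjecture for every $d \geq 2$ and every $n \geq 2d+1$.
Thus, a single number determines the cyclic arrangement up to isomorphism.
Our argument is computer-free except for the two pairs $(d,n) = (3,7)$ and $(4,9)$, for which we quote \cite{HKMS23}.
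It also characterizes the alternating oriented matroid by its number of $k$-neighborly reorientations.
We do not settle the conjecture for $n \leq 2d$.

Our result has a parallel in Medina-Mardones' characterization of Steenrod's \mbox{cup-$i$} products \cite{Med18}.
There, after indexing faces by their complements, a free and irreducible \mbox{cup-$i$} construction selects partitions of vertex sets, never together with their transpositions.
Working in the mod~$2$ group ring of an elementary abelian $2$-group, and using sums over all partitions of a set, he shows that this selection must be Steenrod's alternating one.
The circuits of a uniform oriented matroid are data of the same kind, and Steenrod's selection gives the cyclic arrangement.
Our proof also takes place in that group ring, where the unknown signs of the circuits disappear and sums over partitions solve the resulting equations.
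In the critical case $n = 2d+1$ we need one more binary digit, and there the analogue of freeness produces the decisive odd count.

\subsection*{Related work}

Roudneff's inequality was established for $d = 3$ in \cite{Ram99}, for $d = 4$ in \cite{HKMS23}, and for Lawrence oriented matroids in \cite{MR15}.
Its extension to $k$-neighborly reorientations was proposed in \cite{HKM23}, where some low ranks are treated, and was verified asymptotically in $n$ in \cite{HM25}.
Our subject is the case of equality.
Since it requires a linear-algebraic form of the inequality in all dimensions, which these references do not provide, we prove one along the way.

Several of our tools are classical.
The filtration by degree of the functions on the cells of an arrangement is due to Varchenko and Gelfand \cite{VG87}.
Polynomials in the adjacency operator of the cube are standard in coding theory since Delsarte \cite{Del73}, and the inclusion--exclusion in Lemma~\ref{l:partition} is familiar from null designs \cite{FP83}.
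For the relation between alternating oriented matroids and cyclic orders see \cite{CD00}.

\subsection*{Outline}

Section~\ref{s:statement} contains the definitions and the statement of our results, which Section~\ref{s:reformulation} translates into the language of functions on a cube.
Section~\ref{s:existence} examines the cyclic arrangement.
In Section~\ref{s:parity} we prove a vanishing theorem by reduction modulo~$2$, and in Section~\ref{s:heredity} we show how to recognize cyclic arrangements from their contractions.
These are combined in Section~\ref{s:proof} to prove the main theorem.
Section~\ref{s:examples} discusses the hypotheses, and Section~\ref{s:others} treats faces of lower dimension.

\section{Complete cells}\label{s:statement}

Let $E$ be a set with $n$ elements and let $Q^E = \set{\pm 1}^E$ be the cube of sign vectors.
For $T \in Q^E$ and $u \in E$ we write $T^u$ for the result of changing the sign of $T$ at $u$.
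We abbreviate $A \cup \set{u}$ and $A \setminus \set{u}$ to $A + u$ and $A - u$.
Our reference for oriented matroids is \cite{BLSWZ99}.

\subsection{Neighborly sign vectors}

Let $M$ be an oriented matroid of rank $r$ on $E$.
A sign vector $T$ \defn{disagrees} with a circuit $X$ at an element $u$ of its support if $T_u = -X_u$.
We say that $T$ is \defn{$k$-neighborly} if it disagrees with every circuit at more than $k$ elements, and we denote the set of these sign vectors by $\cN_k(M)$.
Since circuits come in opposite pairs, $\cN_k(M) = -\cN_k(M)$.

The elements of $\cN_0(M)$ are the topes of $M$, and $T \in \cN_1(M)$ if and only if $T$ and all the $T^u$ are topes.
By the topological representation theorem \cite{FL78}, isomorphism classes of arrangements of $n$ pseudohyperplanes in $\Proj^d$ correspond to reorientation classes of simple oriented matroids of rank $d+1$ on $n$ elements.
Under this correspondence, complete cells are the pairs $\pm T$ in $\cN_1(M)$.

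\subsection{Cyclic oriented matroids}

We say that $M$ is \defn{cyclic} if there are a linear order on $E$ and $\tau \in Q^E$ such that the circuits of $M$ are the sign vectors
\[
\boxed{X_{u_j} = \pm (-1)^j \, \tau_{u_j}}
\]
supported on the subsets $\set{u_1 < \dots < u_{r+1}}$.
If $\tau$ is constant, $M$ is said to be \defn{alternating}.
Cyclic oriented matroids are those associated to cyclic arrangements.

\subsection{Main Theorem}\label{ss:main_theorem}

\textit{Let $d \geq 2$ and $n \geq 2d+1$.
Up to isomorphism, the cyclic arrangement is the only arrangement of $n$ pseudohyperplanes in $\Proj^d$ having at least $\sum_{i=0}^{d-2} \binom{n-1}{i}$ complete cells, and it has exactly that many.}

\medskip
This is the first case of the following statement.
From now on we write
\[
s = r - 2k, \qquad b(n,s) = 2 \sum_{i=0}^{s-1} \binom{n-1}{i}.
\]

\begin{theorem}\label{t:general}
	Let $M$ be an oriented matroid of rank $r$ on $n$ elements, and assume that one of the following holds:
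	\begin{enumerate}
		\item $k = 1$, $s \geq 1$ and $n \geq 2s+3$.
		\item $k \geq 1$, $s \geq 2$ and $n \geq 2s+2k+2$.
	\end{enumerate}
	Then $\bars{\cN_k(M)} \leq b(n,s)$, with equality if and only if $M$ is cyclic.
\end{theorem}

\section{Reformulation}\label{s:reformulation}

In this section we index circuits by the complements of their supports, and we replace sets of sign vectors by spaces of functions.
Until \S\ref{ss:nonuniform}, $M$ is uniform with corank $c = n - r \geq 1$.

\subsection{A dual description}

Let $\chi$ be a chirotope of the dual of $M$.
It assigns a sign to each ordered $c$-tuple of distinct elements, and this sign is reversed by transpositions.
The circuits of $M$ are the sign vectors
\[
v \mapsto \pm\chi(P, v), \qquad v \in E \setminus P,
\]
where $P$ is a set with $c-1$ elements, ordered arbitrarily.
Each circuit $X$ has $s+2k+1$ elements, so
\begin{equation}\label{eq:balanced}
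	T \in \cN_k(M) \iff \Big\lvert \sum_u T_u X_u \Big\rvert \leq s-1 \ \text{ for every circuit } X.
\end{equation}
The circuits of the deletion $M \setminus e$ are those of $M$ avoiding $e$.
The circuits of the contraction $M/e$ are obtained by removing $e$ from those containing it.

Let $Z_j = Q^E \setminus \cN_j(M)$ be the set of sign vectors having at most $j$ disagreements with some circuit.
If $T \in Z_{j-1}$ then $T^u \in Z_j$ for every $u$.
For $R \subseteq E$, an \defn{$R$-cube} is a subset of $Q^E$ obtained by fixing all coordinates outside $R$.

\begin{lemma}\label{l:cubes}
	If $\bars{R} \leq c-1$ then $Z_0$ contains an $R$-cube, and if $\bars{R} \leq c$ then $Z_1$ contains one.
	More precisely, if $\bars{R} = c$ and $u \in R$, then $Z_1$ contains the $R$-cube defined by $T_v = \chi(R-u, v)$ for $v \notin R$.
\end{lemma}

\begin{proof}
	If $\bars{P} = c-1$, the sign vectors extending the circuit $\chi(P, \cdot)$ form a $P$-cube in $Z_0$.
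	Letting one more coordinate vary creates at most one disagreement.
	For smaller sets we pass to subcubes.
\end{proof}

\subsection{Functions on the cube}

Every function $\phi \colon Q^E \to \mathbb{Q}$ has a unique expansion
\[
\phi = \sum_{F \subseteq E} \widehat\phi(F)\, t_F, \qquad t_F(T) = \prod_{u \in F} T_u.
\]
The \defn{degree} of $t_F$ is $\bars{F}$, and $\phi_j$ denotes the homogeneous component of $\phi$ of degree $j$.
We use the operators
\[
\partial_R \phi = \sum_{F \supseteq R} \widehat\phi(F)\, t_{F \setminus R},
\qquad
(L\phi)(T) = \sum_{u \in E} \phi(T^u).
\]
The value $\partial_R\phi(T)$ is the average of $t_R \phi$ over the $R$-cube through $T$, so it is zero if $\phi$ vanishes on that cube.
The operator $L$ multiplies $t_F$ by $n - 2\bars{F}$, and if $\phi$ vanishes on $Z_j$ with $j \geq 1$ then $L\phi$ vanishes on $Z_{j-1}$.

Fix $k \geq 1$ with $s \geq 1$ and set
\[
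D = c + 2k - 1 = n - s - 1.
\]
Let $\Phi(M)$ be the space of functions supported on $\cN_k(M)$ that satisfy $\phi(-T) = (-1)^D \phi(T)$.
The latter condition says that only monomials of degree congruent to $D$ modulo $2$ occur in $\phi$.
We have
\begin{equation}\label{eq:dimension}
	\dim \Phi(M) = \tfrac12 \bars{\cN_k(M)}.
\end{equation}
If $c \geq 2$, deleting an element $e$ preserves $s$ and lowers $n$, $c$ and $D$ by one.
A sign vector that is not $k$-neighborly for $M \setminus e$ has no $k$-neighborly extension, so $\partial_e$ defines a map
\begin{equation}\label{eq:derivative}
	\partial_e \colon \Phi(M) \to \Phi(M \setminus e).
\end{equation}

\section{Existence}\label{s:existence}

We now verify that cyclic oriented matroids have the required number of neighborly sign vectors.

\begin{theorem}\label{t:existence}
	Let $M$ be cyclic, $k \geq 0$ and $s \geq 1$.
	Then $\bars{\cN_k(M)} \geq b(n,s)$, and $\cN_k(M)$ contains an $S$-cube for every set $S$ with $s-1$ elements.
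\end{theorem}

\begin{proof}
	After reorienting we may assume that $M$ is alternating on $E = \set{1, \dots, n}$.
	Let $T$ have at most $s-1$ sign changes.
	The support of a circuit $X$ splits into at most $s$ consecutive blocks on which $T$ is constant, and each of them contributes $0$ or $\pm 1$ to $\sum_u T_u X_u$.
	This sum is congruent to $s+1$ modulo $2$, so its absolute value is at most $s-1$, and $T \in \cN_k(M)$ by \eqref{eq:balanced}.
	There are $b(n,s)$ such sign vectors.
	They include the signs on $E$ of the $2^{s-1}$ polynomials $\prod_{a \in S} (z - a \pm \frac12)$, which form an $S$-cube.
\end{proof}

\begin{remark*}
	In \cite{Med18}, Steenrod's construction splits a set $\set{u_1 < u_2 < \dotsb}$ of integers according to the parity of $u_j + j$.
	These partitions are the circuits of the cyclic oriented matroid with $\tau_u = (-1)^u$.
\end{remark*}

\subsection{The plane}\label{ss:plane}

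We record the elementary fact that a uniform oriented matroid of rank $3$ with a complete cell is cyclic.
Reorient it so that this cell is positive, and order $E$ along the boundary of the cell.
Given $u_1 < u_2 < u_3 < u_4$, the positive cell of the corresponding subarrangement is a quadrilateral with its sides in the same cyclic order.
Crossing one of its vertices changes the signs of two consecutive sides and yields a tope.
The circuit on these four elements, which has two signs of each kind, therefore cannot have equal signs on consecutive sides.
That is, it alternates.

\section{Parity}\label{s:parity}

The goal of this section is to show that $\Phi(M)$ has no non-zero element of degree at most $D$ when $n \geq 2s+2k+1$.
We first isolate the top component of such a function and then reduce it modulo $2$.

\begin{lemma}\label{l:homogeneity}
	If $\phi \in \Phi(M)$ has degree at most $D$, then $\phi_j = 0$ for $j \leq c$, and $\phi_D$ vanishes on $Z_1$.
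	In particular, if $k = 1$ then $\phi$ is homogeneous of degree $c+1$.
\end{lemma}

\begin{proof}
	We first observe that a function $\psi$ of degree at most $c-1$ vanishing on $Z_0$ is zero.
	Indeed, if $t_R$ is a monomial of maximal degree in $\psi$, then $\partial_R \psi$ is the non-zero constant $\widehat\psi(R)$, contradicting Lemma~\ref{l:cubes}.

	Write $\phi = \phi_{c+1} + \phi_{c+3} + \dots + \phi_D + \phi'$, where $\phi'$ has degree at most $c-1$.
	Let $\lambda_1, \dots, \lambda_k$ be the eigenvalues of $L$ in the degrees $c+1, c+3, \dots, D$.
	Since $\phi$ vanishes on $Z_k$, the function $(L - \lambda_1) \dotsm (L - \lambda_k)\phi$ vanishes on $Z_0$.
	It is obtained from $\phi'$ by multiplying each homogeneous component by a non-zero scalar, so $\phi' = 0$ by our observation.
	It follows that $(L - \lambda_1) \dotsm (L - \lambda_{k-1})\phi$ is a non-zero multiple of $\phi_D$, and this function vanishes on $Z_1$.
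\end{proof}

\subsection{Sums over partitions}

Functions with integer coefficients form the group ring $\mathbb{Z}[C_2^{\,n}]$.
Its reduction $\F[C_2^{\,n}]$ is the Koszul model of \cite{Med18}, and on it the evaluations at all sign vectors coincide.
Explicitly, for an integer-valued function $f$ on subsets of $E$, define
\[
\mu_f(R) = \sum_{F \supseteq R} f(F).
\]
If $\psi = \sum_F f(F)\, t_F$, then $\partial_R\psi(T) \equiv \mu_f(R)$ for every $T$.
Here and below, congruences are modulo $2$.
Consequently,
\begin{equation}\label{eq:moment}
	\psi \text{ vanishes on some $R$-cube} \ \Longrightarrow \ \mu_f(R) \equiv 0,
\end{equation}
whatever the position of that cube.
We solve these equations by summing over all ordered partitions of a set, i.e., over the summands of its partition chain in the sense of \cite{Med18}.

\begin{lemma}\label{l:partition}
	For every $K \subseteq E$ we have
	\[
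	\sum_{R \sqcup R' = K} \mu_f(R) \ \equiv \sum_{F \cap K = \emptyset} f(F).
	\]
\end{lemma}

\begin{proof}
	The term $f(F)$ occurs $2^{\bars{F \cap K}}$ times on the left.
\end{proof}

\begin{theorem}\label{t:vanishing}
	Let $k, s \geq 1$ and $n \geq 2s+2k+1$.
	Every $\phi \in \Phi(M)$ of degree at most $D$ is zero.
\end{theorem}

\begin{proof}
	Suppose that $\phi \neq 0$, and let $t_{F_1}$ be one of its monomials of maximal degree.
	Choose $A \subseteq E \setminus F_1$ with $\bars{A} = D - \bars{F_1}$, an even number.
	Then $t_A\phi$ belongs to $\Phi(M)$ and has degree exactly $D$.
	We may therefore assume that $\phi_D \neq 0$ and, after scaling, that the coefficients $f(F)$ of $\phi_D$ are integers and some $f(F_0)$ is odd.

	By Lemma~\ref{l:homogeneity}, Lemma~\ref{l:cubes} and \eqref{eq:moment}, we have $\mu_f(R) \equiv 0$ whenever $\bars{R} \leq c$.
	The set $K = E \setminus F_0$ has $s+1$ elements, and the hypothesis on $n$ says that $s+1 \leq c$.
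	Since $F_0$ is the only set of cardinality $D$ disjoint from $K$, Lemma~\ref{l:partition} gives $f(F_0) \equiv 0$, a contradiction.
\end{proof}

\begin{corollary}\label{c:bound}
	Let $k, s \geq 1$ and $n \geq 2s+2k+1$.
	Then $\bars{\cN_k(M)} \leq b(n,s)$.
	If equality holds, then for every set $S$ with $s-1$ elements there is $\phi^S \in \Phi(M)$ such that $\phi^S - t_{E \setminus S}$ has degree at most $D$.
\end{corollary}

\begin{proof}
	By Theorem~\ref{t:vanishing}, an element of $\Phi(M)$ is determined by its coefficients in the degrees $D+2, D+4, \dotsc$.
	The number of these is
	\[
	\binom{n}{s-1} + \binom{n}{s-3} + \dotsb = \sum_{i=0}^{s-1} \binom{n-1}{i},
	\]
	so \eqref{eq:dimension} gives the inequality.
	If it is an equality, these coefficients can be prescribed arbitrarily, and $t_{E \setminus S}$ has degree $D+2$.
\end{proof}

\section{Heredity}\label{s:heredity}

In this section we show that the cubes found in Theorem~\ref{t:existence} occur only for cyclic oriented matroids.
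The proof is an induction over contractions, based on the following gluing statement.

\begin{lemma}\label{l:gluing}
	Let $r \geq 4$ and $n \geq \max(8, r+2)$.
	If $M/e$ is cyclic for every $e \in E$, then $M$ is cyclic.
\end{lemma}

\begin{proof}
	Let $X^U$ denote either of the two circuits supported on $U$.
	Consider distinct elements $u, u', v, w$ and a set $W$ of cardinality $r$ containing $u, u'$ but neither $v$ nor $w$.
	The sign
	\[
	\rho_W(u,u';v,w) = X^{W+v}_{u}\, X^{W+v}_{u'}\, X^{W+w}_{u}\, X^{W+w}_{u'}
	\]
	does not depend on the choice of circuits and is invariant under reorientation.
	For an oriented matroid that is cyclic with respect to an order $<$, it is $-1$ precisely when exactly one of $v, w$ lies between $u$ and $u'$.
	We denote the sign given by this rule by $\rho_<(u,u';v,w)$.

	Let $<_e$ be an order on $E - e$ with respect to which $M/e$ is cyclic.
	Computing in $M/e$ we obtain
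	\[
	\rho_W(u,u';v,w) = \rho_{<_e}(u,u';v,w) \quad \text{for every } e \in W \setminus \set{u,u'}.
	\]
	Since $r \geq 4$ and $n \geq r+2$, any two elements outside $\set{u,u',v,w}$ lie in a common such $W$.
	Hence, neither side depends on $W$ or $e$.
	We write $\rho$ for the resulting function on quadruples, and notice that on every proper subset of $E$ it is induced by a linear order.

	We claim that $\rho$ is induced by a linear order on $E$.
	On a set with at least four elements, two orders induce the same function if and only if they differ by a rotation and possibly a reversal.
	This is because $u$ and $u'$ are cyclically adjacent precisely when $\rho_<(u,u';v,w) = 1$ for all $v, w$.
	Fix three elements $a_0, a_1, a_2$.
	Each proper subset of $E$ containing them then has a unique order inducing $\rho$ in which $a_0$ is the minimum and $a_1 < a_2$.
	By uniqueness, these orders are compatible with restriction.
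	As $n \geq 8$, any four elements lie in one of these subsets, so the orders assemble into a linear order on $E$ inducing $\rho$.

	Let $A^U$ denote the circuits of the alternating oriented matroid of rank $r$ for this order, and set
	\[
	\tau_U(u,u') = X^U_u\, X^U_{u'}\, A^U_u\, A^U_{u'}.
	\]
	Since both oriented matroids have the same signs $\rho_W$, this sign is unchanged when an element of $U \setminus \set{u,u'}$ is exchanged for one outside $U$.
	Such moves connect all supports containing $u$ and $u'$, so $\tau_U(u,u') = \tau(u,u')$ is independent of $U$.
	Choosing $U$ to contain three given elements shows that $\tau(u,u')\,\tau(u',u'')\,\tau(u'',u) = 1$.
	Therefore $\tau(u,u') = \tau_u \tau_{u'}$ for some $\tau \in Q^E$, and $X^U = \pm\tau A^U$ for every $U$.
\end{proof}

\begin{theorem}\label{t:cubes}
	Let $k \geq 1$, $s \geq 2$ and $n \geq 2s+2k+1$.
	If $\cN_k(M)$ contains an $S$-cube for every set $S$ with $s-1$ elements, then $M$ is cyclic.
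\end{theorem}

\begin{proof}
	We use induction on $s$.
	If $s = 2$, then $\cN_k(M)$ contains an edge of the cube in each direction.
	Choose one per direction and add their opposites.
	This gives a graph with $2n$ edges and, by Corollary~\ref{c:bound}, at most $2n$ vertices, so it has a cycle.
	A cycle uses each direction an even number of times.
	Hence, it contains both chosen edges in some direction, and with them two opposite vertices.
	Each arc between these uses every direction an odd number of times, so exactly once.

	After reorienting $M$ and ordering $E$ along one of these arcs, we may assume that $\cN_k(M)$ contains the sign vectors $T^{(0)}, \dots, T^{(n)}$, where $T^{(j)}$ is positive exactly on the first $j$ elements.
	A circuit $X$ has an odd number of elements, so by \eqref{eq:balanced} the sum $\sum_u T^{(j)}_u X_u$ is always $\pm 1$.
	It changes by $2X_u$ when $j$ reaches an element $u$ of the support.
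	The signs of $X$ must therefore alternate.

	Let $s \geq 3$ and $e \in E$.
	If both extensions of $T \in Q^{E-e}$ are in $\cN_k(M)$, then $T \in \cN_k(M/e)$ by \eqref{eq:balanced}.
	Thus, the cubes with $e \in S$ show that $M/e$ satisfies our hypotheses for the parameters $s-1$ and $n-1$.
	By induction $M/e$ is cyclic.
	Since $r \geq 5$, $n \geq 9$ and $c \geq 4$, Lemma~\ref{l:gluing} applies.
\end{proof}

\section{Main proof}\label{s:proof}

We now prove Theorem~\ref{t:general}, and with it the main theorem.
For uniform oriented matroids, Corollary~\ref{c:bound} gives the inequality and Theorem~\ref{t:existence} shows that cyclic ones attain it.
Let $M$ be uniform with $\bars{\cN_k(M)} = b(n,s)$.
We must show that it is cyclic.

Fix a set $S$ with $s-1$ elements and let $\phi = \phi^S$ be the function provided by Corollary~\ref{c:bound}.
For $e \in S$, the operator $\partial_e$ annihilates $t_{E \setminus S}$, so by \eqref{eq:derivative}
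\begin{equation}\label{eq:low}
	\partial_e\phi \in \Phi(M \setminus e) \text{ has degree at most } D-1.
\end{equation}
Our goal is to prove that
\begin{equation}\label{eq:goal}
	\partial_e \phi = 0 \quad \text{for every } e \in S.
\end{equation}
This says that $\phi$ does not depend on the coordinates in $S$, so its support is a non-empty union of $S$-cubes contained in $\cN_k(M)$.
As $S$ is arbitrary, Theorem~\ref{t:cubes} then shows that $M$ is cyclic when $s \geq 2$.
We establish \eqref{eq:goal} in the first two stages below, treat the small cases in the third, and remove the uniformity assumption in the last.

\subsection{($n \geq 2s+2k+2$)}

\begin{proof}
	The deletion $M \setminus e$ satisfies the hypotheses of Theorem~\ref{t:vanishing}, so \eqref{eq:low} implies \eqref{eq:goal}.
\end{proof}

\subsection{($k = 1$, $n = 2s+3$, $s \geq 4$)}

\begin{proof}
	In this case $n = 2c+1$, $D = c+1$, and $S$ has at least three elements.
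	By \eqref{eq:low} and Lemma~\ref{l:homogeneity} applied to $M \setminus e$, the function $\partial_e\phi$ is homogeneous of degree $c$ for every $e \in S$.
	That is, every monomial of $\phi$ involving an element of $S$ has degree $c+1$.
	Let $f(F) = \widehat\phi(F)$ for the sets $F$ of cardinality $c+1$ that meet $S$.
	Assume, for a contradiction, that $f \neq 0$, and scale $\phi$ so that these values are integers and not all even.
	For every $R$ meeting $S$ we have
	\begin{equation}\label{eq:partial}
		\partial_R \phi = \sum_{F \supseteq R} f(F)\, t_{F \setminus R}.
	\end{equation}
	We will derive two congruences from the vanishing of $\phi$ on $Z_1$.

	The first states that
	\begin{equation}\label{eq:complement}
		f(K + e) \equiv f(E \setminus K) \qquad \text{if } \bars{K} = c \text{ and } e \in S \setminus K.
	\end{equation}
	To see this, consider the function $g(G) = f(G+e)$ on the subsets of $E - e$ of cardinality $c$.
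	If $R \subseteq E - e$ has at most $c-1$ elements, then $Z_1$ contains an $(R+e)$-cube, so $\mu_g(R) \equiv 0$ by \eqref{eq:partial}.
	Lemma~\ref{l:partition} applied to $g$ and $K$ thus reduces to $g(K) \equiv g\big((E - e) \setminus K\big)$, which is \eqref{eq:complement}.
	Since the right-hand side of \eqref{eq:complement} does not involve $e$, we conclude that
	\begin{equation}\label{eq:symmetry}
		f(K + e) \equiv f(K + e') \qquad \text{if } \bars{K} = c \text{ and } e, e' \in S \setminus K.
	\end{equation}

	For the second congruence, write $\chi = (-1)^\sigma$ with $\sigma$ taking values in $\F$.
	Let $R$ be a set with $c$ elements meeting $S$.
	For every $u \in R$, Lemma~\ref{l:cubes} and \eqref{eq:partial} give
	\[
	\sum_{v \notin R} f(R+v)\, \chi(R-u, v) = 0.
	\]
	Subtracting these identities for $u, u' \in R$ and dividing by $2$ we obtain
	\begin{equation}\label{eq:second_digit}
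		\sum_{v \notin R} f(R+v) \big( \sigma(R-u, v) + \sigma(R-u', v) \big) \equiv 0
	\end{equation}
	for any orderings of $R-u$ and $R-u'$.

	Let $A \subseteq S$ have three elements, and let $P$ be an ordered set of cardinality $c-2$ disjoint from $A$.
	Since $\chi$ is alternating, exactly one of $\sigma(P,x,y)$ and $\sigma(P,y,x)$ is non-zero.
	This is the counterpart of the freeness axiom of \cite{Med18}, and, as $A$ contains three pairs, it implies
	\begin{equation}\label{eq:odd}
		\sum_{\substack{x, y \in A \\ x \neq y}} \sigma(P, x, y) = 1.
	\end{equation}
	We now show that $f(F)$ is even whenever $F$ meets $A$, according to the size of the intersection.

	Suppose that $F \supseteq A$ and write $F = P \sqcup A$.
	For each pair $\set{x,y} \subset A$, with remaining element $z$, apply \eqref{eq:second_digit} to $R = P + x + y$ and $\set{u,u'} = \set{x,y}$.
	This gives
	\[
	f(F) \big( \sigma(P,x,z) + \sigma(P,y,z) \big) +
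	\sum_{v \notin F} f(P+x+y+v) \big( \sigma(P,x,v) + \sigma(P,y,v) \big) \equiv 0.
	\]
	By \eqref{eq:symmetry}, the parity of $f(P+x+y+v)$ is the same for the three pairs.
	When we add the three congruences, the terms indexed by each $v \notin F$ therefore cancel, and \eqref{eq:odd} leaves $f(F) \equiv 0$.

	Suppose next that $F \cap A = \set{x}$.
	By \eqref{eq:complement} we have $f(F) \equiv f\big((E \setminus F) + x\big)$.
	The latter set contains $A$, so $f(F) \equiv 0$ by the previous case.

	Finally, suppose that $\bars{F \cap A} = 2$ and write $F \setminus A = P + w$ with $\bars{P} = c-2$.
	By \eqref{eq:symmetry}, we have $f(P+w+x+y) \equiv f(F)$ for all distinct $x, y \in A$.
	For each $x \in A$, apply \eqref{eq:second_digit} to $R = P + w + x$ and $\set{u,u'} = \set{x,w}$.
	The terms with $v \notin A$ are even by the previous case, so
	\[
	f(F) \sum_{y \in A - x} \big( \sigma(P,w,y) + \sigma(P,x,y) \big) \equiv 0.
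	\]
	Summing over $x$, each term $\sigma(P,w,y)$ appears twice, and \eqref{eq:odd} again gives $f(F) \equiv 0$.

	Every set meeting $S$ meets some three-element subset of $S$.
	Hence, all values of $f$ are even, a contradiction.
	This proves \eqref{eq:goal}.
\end{proof}

\subsection{(Small cases)}

\begin{proof}
	What remains of Theorem~\ref{t:general} for uniform $M$ is $k = 1$ with $s = 1$, and $k = 1$ with $(r,n) = (4,7)$ or $(5,9)$.
	The first case is \S\ref{ss:plane}.
	For the others we quote the computation of \cite{HKMS23}: among the reorientation classes of uniform oriented matroids of rank $5$ on $9$ elements, that of the alternating one is the only one attaining the maximal number of complete cells \cite[Theorem~4.2]{HKMS23}, and the same is true in rank $4$ on $7$ elements \cite[end of \S4]{HKMS23}.
\end{proof}

\subsection{(Non-uniform oriented matroids)}\label{ss:nonuniform}

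\begin{proof}
	Let $M$ be arbitrary.
	We use that it is the image under a weak map of a uniform oriented matroid $\widetilde M$ of the same rank on $E$ \cite[\S7.7]{BLSWZ99}.
	Explicitly, for every circuit $\widetilde X$ of $\widetilde M$ there is a circuit $X$ of $M$ with $X^+ \subseteq \widetilde X^+$ and $X^- \subseteq \widetilde X^-$.
	Therefore $\cN_k(M) \subseteq \cN_k(\widetilde M)$, which proves the inequality.

	If equality holds, then $\widetilde M$ is cyclic and $\cN_k(M) = \cN_k(\widetilde M)$.
	Suppose that $M$ has a circuit $X$ with at most $r = s+2k$ elements.
	Choose $S$ of cardinality $s-1$ so that at most $2k+1$ elements of the support of $X$ lie outside $S$.
	By Theorem~\ref{t:existence}, $\cN_k(M)$ contains an $S$-cube.
	Outside $S$, the vertices of this cube have at most $k$ disagreements with one of $\pm X$, and some vertex has no disagreement with it inside $S$.
	This vertex is not $k$-neighborly, a contradiction.
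	Hence, $M$ is uniform and has the same circuits as $\widetilde M$.
	This completes the proof of Theorem~\ref{t:general}.
\end{proof}

\section{On the hypotheses}\label{s:examples}

In this section we indicate which hypotheses of Theorem~\ref{t:general} are necessary and which cases remain open.

\subsection{Removing $k \geq 1$}

Every uniform oriented matroid of rank $r$ on $n$ elements has $b(n,r)$ topes, so there is no uniqueness for $k = 0$.

\subsection{Removing $s \geq 2$}

There is a $2$-neighborly $4$-polytope with $8$ vertices that is not combinatorially equivalent to a cyclic polytope \cite[\S7.2]{Gru67}.
Its oriented matroid $M$ has rank $5$, and $\cN_2(M)$ contains the two constant sign vectors.
By Corollary~\ref{c:bound} it contains no others, so $\bars{\cN_2(M)} = b(8,1)$.
If $M$ were cyclic, then $\tau \in \cN_2(M)$ would be constant and the polytope would be cyclic.
Therefore, for $k = 2$, the condition $s \geq 2$ cannot be dropped.

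\subsection{Fewer elements}

Theorem~\ref{t:vanishing} fails for $k = 1$ and $n = 2d$.
To see this, let $M$ be alternating of rank $d+1$ on $\set{1, \dots, 2d}$, so that $D = d$, and consider
\[
\phi = (t_1 + t_2)(t_3 + t_4) \dotsm (t_{2d-1} + t_{2d}).
\]
A sign vector in its support has at most $d$ sign changes, even after one coordinate is changed, so it is a complete cell.
Thus, $\phi$ is a non-zero element of $\Phi(M)$ of degree $D$.
Accordingly, for $n \leq 2d$ the cyclic arrangement has more complete cells than \eqref{eq:number}; their number is computed in \cite{FR01}.
Our method does not decide whether it is a maximizer in that range.
For $k \geq 2$ we also leave open the case of equality when $n = 2s+2k+1$.

\section{Other faces}\label{s:others}

For faces of lower dimension, the characterization extends to arrangements with few pseudohyperplanes.
We say that a $j$-dimensional face of a simple arrangement is \defn{complete} if it has a facet on every pseudohyperplane not containing it.

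\begin{corollary}
	Let $3 \leq j \leq \min(d,\, n-d-1)$.
	A simple arrangement of $n$ pseudohyperplanes in $\Proj^d$ has at most
	\[
	\binom{n}{d-j} \sum_{i=0}^{j-2} \binom{n-d+j-1}{i}
	\]
	complete $j$-dimensional faces, with equality if and only if it is cyclic.
\end{corollary}

\begin{proof}
	These faces are the complete cells of the contractions $M/S$ with $\bars{S} = d-j$.
	Each of them is an arrangement of $n-d+j \geq 2j+1$ pseudohyperplanes in $\Proj^j$.
	The main theorem gives the bound, with equality if and only if all of them are cyclic.

	This is the case when $M$ is cyclic, since removing $e$ from an alternating circuit and reversing the signs after $e$ yields an alternating sign vector.
	Conversely, a contraction by fewer than $d-j$ elements has rank at least $5$, corank $n-d-1 \geq 3$, and at least $2j+2 \geq 8$ elements.
	Repeated application of Lemma~\ref{l:gluing} then shows that $M$ is cyclic.
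\end{proof}

\end{document}
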